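# A polynomial-time approximation scheme for paging against any distribution

Claude

*Autonomous unpublished manuscript*

**Abstract.** When page requests come from a known random source, the natural benchmark is the best online eviction policy. The best known polynomial-time guarantee is a factor 2, even for Markov chains. We achieve a factor $1+\varepsilon$ in time $n^{\mathrm{poly}(1/\varepsilon)}$ per request, for $n$ pages, every cache size, and every source whose future can be sampled. This includes all hidden Markov sources. No independence, stationarity or mixing is assumed. An unknown Markov chain or LRU stack distribution adds only a term logarithmic in the horizon. We also prove that optimal Markov paging is NP-hard and has no fully polynomial scheme unless P = NP. For hidden Markov sources, Gap-ETH rules out an exponent $o(1/\varepsilon)$.

## 1. Introduction

### Previous results

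Karlin, Phillips and Raghavan [KPR] studied paging when requests follow a known Markov chain. They characterized the optimal online policy by an exponentially large linear program and gave a polynomial-time constant-factor approximation.

Lund, Phillips and Reingold [LPR] obtained a factor 4 with their *dominating distribution* algorithm. It applies whenever one can compute the probability that one page is requested before another. Pabbaraju and Vakilian [PV] improved its analysis to 2 and extended it to chains learned from samples. Vakilian [V] showed that 2 is tight for this class of algorithms. Coester and Tudose [CT] compute near-optimal policies for Markov task systems, but for paging their running time is exponential.

Bilardi and Versaci [BV] gave an efficient optimal policy for the LRU stack model. They asked for optimal or provably good policies for general hidden Markov sources, and for guarantees when the stack distribution is unknown.

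To our knowledge, neither a factor below 2 nor a hardness result was known for Markov paging.

### Model

There are $n$ pages and a cache of size $k<n$. A *source* is any probability law on sequences of observations $o_1,o_2,\dots$ from a countable set. The observation $o_t$ determines the requested page $r_t$ and may carry side information. Finite sequences are extended by repeating their last request.

The cache starts as a given $k$-set $S_0$, with dummy pages representing empty slots. If $r_t$ is absent, there is a *fault*. The policy then loads $r_t$ and evicts one page, chosen using $o_1,\dots,o_t$ and its own coins. Let $\mathrm{OPT}$ be the infimum of the expected total number of faults over all such policies. Let $\mathrm{OPT}_T$ be the same quantity for the first $T$ requests.

We access the source through a *simulator*. It represents a history by a summary that determines the conditional law of the future, and it updates the summary after each real observation. Given a summary and a set $X$ of pages, it samples a continuation up to the first request outside $X$. It returns that request and the new summary, or reports that no such request ever comes. Simulator operations and draws from explicit rational distributions count as single steps.

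For a finite Markov chain with observed state, a simulator only has to solve a linear system. For a hidden Markov source or the LRU stack model with horizon $T$, it can sample step by step, in time polynomial in $T$ and the size of the model.

### New results

**Theorem 1.** For every $\varepsilon\in(0,1)$ there is a randomized online policy, using $n^{O(\varepsilon^{-11})}$ steps per request, whose expected number of faults is at most $(1+\varepsilon)\mathrm{OPT}$ on every source with $\mathrm{OPT}<\infty$.

This covers every finite horizon, with no additive term. The next theorem covers long-run fault rates and inaccurate models. Write $\mathcal P_T$ for the law of the first $T$ observations under $\mathcal P$.

**Theorem 2.** Suppose the requests follow $\mathcal P$ and the simulator follows $\mathcal M$. There is a policy with the same running time whose expected number of faults on the first $T$ requests is, for every $T$, at most
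$$(1+\varepsilon)\,\mathrm{OPT}_T(\mathcal P)+O(k^2\varepsilon^{-3})\bigl(1+\mathrm{KL}(\mathcal P_T\|\mathcal M_T)\bigr).$$

Taking $\mathcal M=\mathcal P$ gives a policy whose long-run fault rate is within $1+\varepsilon$ of optimal. For an unknown Markov chain, a suitable $\mathcal M$ makes the divergence $O(n^2\log(T+1))$. For an unknown LRU stack distribution it is $O(n\log(T+1))$.

**Theorem 3.**

(a) It is NP-hard to approximate the optimal long-run fault rate of an irreducible Markov chain on $n$ pages within a factor $1+n^{-13}$. Unless $\mathrm{NP}\subseteq\mathrm{BPP}$, the guarantee of Theorem 2 for known Markov chains cannot be achieved in time polynomial in the input size and $1/\varepsilon$.

(b) Assume randomized Gap-ETH. For no function $f$ can a factor $1+\varepsilon$ be achieved on hidden Markov sources in time $f(1/\varepsilon)\,s^{o(1/\varepsilon)}$ per request. Here $s$ is the input size, with the horizon written in unary.

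### Outline of the proof

The algorithm has three parts.

1. A *guide* cuts time into epochs and maintains a reference cache that stays close to the cache of every good policy. Returning to it every $L=O(1/\varepsilon)$ epochs is cheap. This splits the problem into blocks.
2. A *planner* handles one block. It may overfill the cache slightly, so it can evict in batches and make only $L^4$ decisions, however many faults occur. Recursive sampling lets it essentially match every ordinary policy.
3. A *repair* step removes an overflow of $v$ pages at expected cost $O(v)$ per epoch.

The usual online rounding of fractional paging loses a factor 2 [BBK]. We avoid this by planning integrally while few pages are involved, and fractionally only once independent rounding is accurate.

The guide uses the dominating distributions of [LPR]. The planner draws on sparse sampling [KMN] and recursive stochastic subgradient methods [SS, LZ]. Those methods need a bounded number of stages, while methods for many stages such as [ZJ] incur error proportional to the horizon. Our stages are bounded in number and are determined by the planner's own decisions.

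## 2. Preliminaries

**Lemma 4 (standard).** Let $Y_0,Y_1,\dots$ be sets of at most $k$ pages, computed online, with $r_t\in Y_t$ for $t\ge1$. Consider the policy that, at a fault at time $t$, evicts a page outside $Y_t$. Its caches $S_t$ satisfy
$$\#\{\text{faults up to }T\}+|Y_T\setminus S_T|\le |Y_0\setminus S_0|+\sum_{t=1}^T|Y_t\setminus Y_{t-1}|.$$

*Proof.* At a fault, $r_t\in Y_t\setminus S_{t-1}$, so $S_{t-1}\setminus Y_t$ is nonempty. Updating $Y$ raises $|Y\setminus S|$ by at most $|Y_t\setminus Y_{t-1}|$, and each fault lowers it by one. ∎

All policies agree until the first fault. To prove Theorem 1, we wait for that fault, condition on the history including it, and renumber it as time 1. Thus we may assume $\mathrm{OPT}\ge1$.

In Sections 3–5, fix a deterministic comparison policy $\pi$, with caches $S^\pi_t$ and expected cost $c\in[1,\infty)$. The infimum of $c$ over such policies is $\mathrm{OPT}$. Our algorithm does not depend on $\pi$.

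## 3. The guide

Epoch $i$ starts at time $t_i$ with a $k$-set $R_i$ and consists of the requests in $(t_i,t_{i+1}]$. Initially $t_0=0$ and $R_0=S_0$. An epoch may last forever. Sums over $i$ range over the epochs that occur.

Consider an epoch starting at time $s$ with set $R$. Probabilities below are conditional on the past. Let $\tau_p\in(s,\infty]$ be the time of the next request to $p$. Call pages outside $R$ *new*, and let $\nu(t)$ count the distinct new pages requested in $(s,t]$.

For $m\ge1$ and $A\subseteq R$, let $\sigma(m,A)$ be the first time $t>s$ at which either

- $\nu(t)=m$, or
- $\nu(t)\ge1$ and at most $2m$ pages of $A$ remain unrequested in $(s,t]$.

Set $\sigma(m,A)=\infty$ if there is no such time. Call the outcome *full* if $\sigma<\infty$ and $\nu(\sigma)=m$.

The guide runs the epoch as follows.

**Step 1.** Estimate $\alpha(p,q)=\Pr[\tau_p<\tau_q]-\Pr[\tau_q<\tau_p]$ by an empirical average $\hat\alpha$. This matrix is skew-symmetric. By the minimax theorem, every nonempty $B\subseteq R$ has a distribution $\xi_B$ on $B$, computable by linear programming, with
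$$\mathbb E_{p\sim\xi_B}\,\hat\alpha(p,q)\le0\qquad\text{for all }q\in B.$$
Define a random list $p_1,\dots,p_k$ by drawing $p_j$ from $\xi_{R\setminus\{p_1,\dots,p_{j-1}\}}$. Let $\mathcal A_m$ be the law of the set of its first $\min(16m,k)$ entries.

**Step 2.** For $1\le m\le k$, estimate the probability $\phi_m$ that $\sigma(m,A)$ is full when $A\sim\mathcal A_m$. Let $m^*$ be the largest $m$ whose estimate is at least $3/32$, or 1 if there is none.

**Step 3.** Choose $m$ uniformly from $\{m^*,m^*+1\}$ and draw $A\sim\mathcal A_m$. Independently draw $A'\sim\mathcal A_{m^*+1}$. The epoch ends at time $\sigma=\sigma(m,A)$ of the real sequence.

**Step 4.** At that time, add to $R$ the $\nu(\sigma)$ new pages requested. Remove a uniformly random $\nu(\sigma)$-subset of $A'\setminus\{r_\sigma\}$.

Step 4 is possible. If $r_\sigma$ is the first new page, then $\nu(\sigma)=1$ and $r_\sigma\notin A'$. Otherwise the epoch survived its first new page, so $|A'|\ge|A|>2m$. Note that $r_{t_i}\in R_i$ for all $i\ge1$.

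Sampling the order of the times $\tau_p$ takes at most $n+1$ simulator calls. We use $O(\log n)$ samples in each of Steps 1 and 2, so that all estimates are within $1/32$ with probability at least $1-1/(2k)$. In that event we call them *accurate*.

Write $m_i$ and $A_i$ for the choices in epoch $i$. Let $\nu_i\le m_i$ be the number of new pages requested in it, and put $D_i=|R_i\setminus S^\pi_{t_i}|$.

**Lemma 5.** For an absolute constant $C$, we have $\mathbb E\sum_iD_i\le Cc$ and $\mathbb E\sum_i m_i\le Cc$.

*Proof.* Consider one epoch and fix accurate estimates. We have:

- (i) $\phi_{m^*+1}\le1/8$. For $m^*=k$ this holds because $\phi_{k+1}=0$.
- (ii) Either $m^*=1$ or $\phi_{m^*}\ge1/16$. In both cases, given $m=m^*$, the epoch is full or infinite with probability at least $1/16$.

Fix $q\in R$. We first show that, given $m=m^*+1$,
$$\Pr[q\in A]+\Pr[\tau_q\le\sigma]\ge1/4. \tag{1}$$
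This is trivial if $16m\ge k$. Otherwise, count the indices $j\le16m$ with $q\notin\{p_1,\dots,p_{j-1}\}$ and $\tau_{p_j}<\tau_q$. The list is independent of the real future, and $\Pr[\tau_p<\tau_q]\le(1+\alpha(p,q))/2$. Hence each index is counted with probability at most $33/64$.

If $q\notin A$ and $\sigma<\tau_q$, then either the epoch is full or the count is at least $14m$. By (i) and Markov's inequality, this has probability at most $\frac18+\frac{16}{14}\cdot\frac{33}{64}<\frac34$. This proves (1).

Say that $q$ is *cleared* if it is requested in the epoch, is removed in Step 4, or the epoch is infinite. If the second term of (1) is at least $1/8$, then $q$ is cleared with probability at least $1/16$.

Otherwise $\Pr[q\in A']\ge1/8$. Independently of $A'$, with probability at least $1/32$, we have $m=m^*$ and the epoch is full or infinite. In a full epoch of this kind, each page of $A'\setminus\{r_\sigma\}$ is removed with probability at least $m^*/(16(m^*+1))\ge1/32$. So $q$ is cleared with probability at least $2^{-13}$.

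Allowing for inaccurate estimates, every $q\in R_i$ is cleared with probability at least $2^{-14}$, given the past.

Let $f_i$ be the number of faults of $\pi$ in epoch $i$. Every page of $R_{i+1}\setminus S^\pi_{t_{i+1}}$ was either evicted by $\pi$ in epoch $i$ or is an uncleared page of $R_i\setminus S^\pi_{t_i}$. Setting the variables of nonexistent epochs to zero,
$$\mathbb E D_{i+1}\le(1-2^{-14})\,\mathbb E D_i+\mathbb E f_i .$$
Since $D_0=0$, summing gives $\mathbb E\sum_i D_i\le2^{14}c$.

Each new page requested in epoch $i$ either causes a fault of $\pi$ or lies in $S^\pi_{t_i}\setminus R_i$. The latter set has size $D_i$, so $\nu_i\le f_i+D_i$.

Given accurate estimates, (ii) yields $\mathbb E\max(\nu_i,1)\ge m^*/32$, while $m_i\le2m^*$. We always have $m_i\le2k$, so inaccurate estimates contribute at most 1 to the expectation of $m_i$. Therefore, given that epoch $i$ occurs,
$$\mathbb E\,m_i\le65\,\mathbb E\max(\nu_i,1).$$
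Only an infinite epoch can have $\nu_i=0$. Thus $\mathbb E\sum_i m_i\le65(1+c+2^{14}c)$, and $c\ge1$ finishes the proof. ∎

## 4. The planner

Fix an integer $L\ge2$ and group the epochs into *blocks*. The first block has a uniformly random number of epochs in $\{1,\dots,L\}$, and each later block has $L$.

Let $\mu_i$ be the sum of $m_j$ over the epochs $j\le i$ in the block of $i$. It is nondecreasing within a block, and
$$\sum_i\mu_i\le L\sum_i m_i. \tag{2}$$
For $t_i\le t<t_{i+1}$, call $i$ the *current epoch* and write $\mu=\mu_i$.

### 4.1 Dynamics

The planner maintains a vector $x\in[0,1]^n$, initially $\mathbf 1_{S_0}$. Write $|x|$ for the sum of its coordinates. At time $t$ it does the following.

1. It pays $1-x(r_t)$ and sets $x(r_t)=1$.
2. It advances the guide. If a block ends, it pays $\sum_{p\in R}(1-x(p))$ for the updated set $R$ and resets $x$ to $\mathbf 1_R$.
3. If $|x|>k+\mu/L^2$ and it has made fewer than $L^3$ decisions in the current epoch, it makes a *decision*. This replaces $x$ by a vector in
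$$K(x)=\{y:\ 0\le y\le x,\ \ y(r_t)=1,\ \ |y|=k\}.$$
The chosen vector will be integral whenever $\mu\le L^7$.

Let $x_t$ be the resulting vector and $\Gamma$ the total payment.

Every page in the support of $x$ belongs to the block's initial set $R$ or has been requested in the block. The same holds for the guide's current set. So a page outside the initial set is new when it is first requested in the block. Hence, both before and after a decision,
$$k\le|x|\le|\operatorname{supp}x|\le k+\mu. \tag{3}$$

Let $w_i$ be the mass removed by decisions at times in $[t_i,t_{i+1})$. Mass is paid for when it enters, and $|x|$ never falls below its initial value $k$. Therefore
$$\sum_i w_i\le\Gamma. \tag{4}$$
If epoch $i$ uses all $L^3$ decisions, then $w_i\ge L\mu_i$. Otherwise $|x_t|\le k+\mu_i/L^2$ throughout it. Together with (3), this gives in both cases
$$0\le|x_t|-k\le\mu_i/L^2+w_i/L\qquad(t_i\le t<t_{i+1}). \tag{5}$$

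### 4.2 Making a decision

A *state* $\omega$ consists of the history, the guide's state, the number of epochs left in the block, $\mu$, and the decision count of the current epoch. The algorithm stores only the simulator's summary of the history. When a decision is being made, it is already included in the count.

A *price function* is an affine function $\ell(z)=a-\langle g,z\rangle$ with $g\in[0,1]^n$. In particular it is nonincreasing. For a set $Q$, let $z^Q$ be $z$ with its coordinates in $Q$ set to 1. Put $N=(6n^2L^9)^2$. We define two mutually recursive procedures, each using fresh randomness.

**Probe$(\omega,y)$.** Simulate the source, guide and planner from state $\omega$ and vector $y$ until the next decision is due or the block ends. Let $Q$ be the set of pages requested in this stretch, which may be infinite. Define $\ell'$ as follows.

- If the block ends with set $R$, let $\ell'(z)=\sum_{p\in R}(1-z(p))$.
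- If the stretch is infinite, let $\ell'=0$.
- If a decision is due in state $\omega'$, let $\ell'$ be the function returned by Decide$(\omega',y^Q)$.

Return the price function
$$\ell(z)=\sum_{p\in Q}(1-z(p))+\ell'(z^Q). \tag{6}$$

**Decide$(\omega,x)$.** This returns an action in $K(x)$ and a price function. Let $r$ be the current request.

*Small case: $\mu\le L^7$.* Here $x$ is integral. For each integral $y\in K(x)$, call Probe$(\omega,y)$ independently $N$ times and average the returned functions at $y$. Return a $y$ with the smallest average, and the constant function equal to that average.

*Large case: $\mu>L^7$.* Start at any $y_1\in K(x)$. For $j=1,\dots,N$, let $\ell_j(z)=a_j-\langle g_j,z\rangle$ be the output of Probe$(\omega,y_j)$. Let $y_{j+1}$ be the Euclidean projection of $y_j+g_j/\sqrt N$ onto $K(x)$. The action returned is $y_j$ for a uniformly random $j\le N$.

To define the returned function, write $\bar\ell=\frac1N\sum_j\ell_j=a-\langle g,\cdot\rangle$. One minimizes $\bar\ell$ over $K(x)$ by filling the pages $p\ne r$ up to $x(p)$, in decreasing order of $g(p)$, until their total mass is $k-1$. Since $|x|>k$, some page is not filled completely. Let $\lambda$ be the value of $g$ at the first such page. Return
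$$\ell'(z)=a-g(r)-\lambda(k-1)-\sum_{p\ne r}(g(p)-\lambda)_+\,z(p).$$
This price function satisfies
$$\ell'(z)\le\bar\ell(z)\qquad\text{whenever }z\ge0,\ z(r)=1,\ |z|=k, \tag{7}$$
$$\ell'(x)=\min_{y\in K(x)}\bar\ell(y). \tag{8}$$
For (7), replacing $(g(p)-\lambda)_+$ by $g(p)-\lambda$ turns the formula into $\bar\ell(z)$. For (8), the greedy minimizer equals $x(p)$ at pages $p\neq r$ with $g(p)>\lambda$, and equals 0 at those with $g(p)<\lambda$.

The real planner makes each decision by calling Decide and taking the returned action.

**Running time.** During a probe, a request changes nothing if its page has already been requested since the later of the probe's start and the epoch's start. The simulator skips such requests. So a probe takes $\mathrm{poly}(n,L)$ steps apart from its one recursive call, even if its stretch is infinite.

By (3), the small case has at most $n^{L^7}$ candidates. A block has at most $L^4$ decisions, which bounds the recursion depth. A decision therefore takes
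$$(Nn^{L^7})^{L^4}\,\mathrm{poly}(n,L)=n^{O(L^{11})}$$
steps. All numbers have $\mathrm{poly}(n,L)$ bits. Indeed, slopes have denominators dividing $N^{L^4}$, and each vector results from at most $NL^4$ projections, each multiplying the common denominator by at most $n$.

### 4.3 Analysis

Let $F(\omega,y)$ be the planner's expected remaining payment in the block, from state $\omega$ and vector $y$.

For a $k$-set $S$, let $V(\omega,S)$ be the infimum of the expected remaining block cost over ordinary policies that start with cache $S$ and may observe the guide. This cost is the number of faults, plus $|R\setminus S_{\rm end}|$ if the block ends with guide set $R$ and cache $S_{\rm end}$. The value $V$ does not depend on the planner's vector or decision count.

**Lemma 6.** Let $(\omega,y)$ be the start of a block or an argument of Probe, and suppose the rules allow at most $d$ further decisions in the block. The output $\ell$ of Probe$(\omega,y)$ satisfies:

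(a) $F(\omega,y)\le\mathbb E\,\ell(y)+dL^{-5}$;

(b) $\mathbb E\,\ell(\mathbf 1_S)\le V(\omega,S)$ for every $k$-set $S$, provided that $\mu>L^7$ or $y=\mathbf 1_S$.

*Proof.* We induct on $d$. The simulated stretch has the same law as the real one. When $d=0$ it cannot end in a decision, so the arguments below include the base case.

**(a)** The requests in the stretch cost the planner exactly $\sum_{p\in Q}(1-y(p))$. If the block ends or the stretch is infinite, the rest of its payment is exactly $\ell'(y^Q)$.

Otherwise, condition on a decision in state $\omega'$ with vector $x=y^Q$. For $z\in K(x)$, let $G(z)$ be the expected value at $z$ of the output of Probe$(\omega',z)$. By induction, $F(\omega',z)\le G(z)+(d-1)L^{-5}$ for every possible action $z$. In view of (6), it suffices to show that the returned action $y'$ satisfies
$$\mathbb E\,G(y')\le\mathbb E\,\ell'(x)+L^{-5}. \tag{9}$$

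In the large case, both the diameter of $K(x)$ and the gradient norms are at most $\sqrt n$. The regret bound for online gradient descent [Z] and (8) give, on every run,
$$\frac1N\sum_j\ell_j(y_j)\le\min_{K(x)}\bar\ell+\frac n{\sqrt N}\le\ell'(x)+L^{-5}.$$
The left side has expectation $\mathbb E\,G(y')$, which proves (9).

For the small case, note that each level of Probe or Decide raises the bound on the absolute constant term by at most $n$. So all returned functions are bounded in absolute value by $5nL^4$ on $[0,1]^n$. There are at most $2^n$ candidates. By Hoeffding's maximal inequality, the expected maximum amount by which $G$ exceeds a candidate's empirical average is at most
$$5nL^4\sqrt{2n\ln2/N}\le L^{-5}.$$
This again proves (9).

**(b)** Run any ordinary policy from $S$. Given $(\omega,y)$, the end of the stretch is a stopping time for the observations and the guide. During the stretch the policy has at least $|Q\setminus S|$ faults. This is the first term of (6) at $z=\mathbf 1_S$, so the case of an infinite stretch is settled.

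At the end of a finite stretch, the policy holds a $k$-set $S'\subseteq S\cup Q$ containing the current request. Condition on the stretch and on $S'$. We show that $\mathbb E\,\ell'(\mathbf 1_{S\cup Q})$ is at most the policy's expected remaining cost.

If the block ends, then $\ell'(\mathbf 1_{S\cup Q})=|R\setminus(S\cup Q)|\le|R\setminus S'|$.

If a large-case decision is due in state $\omega'$, monotonicity and (7) give
$$\ell'(\mathbf 1_{S\cup Q})\le\ell'(\mathbf 1_{S'})\le\frac1N\sum_j\ell_j(\mathbf 1_{S'}).$$
By induction, each summand has conditional expectation at most $V(\omega',S')$, whatever the iterate $y_j$ is.

If a small-case decision is due, then $\mu\le L^7$ held at $\omega$ too, so $y=\mathbf 1_S$. Thus $\mathbf 1_{S'}$ is one of the candidates. The returned constant is at most that candidate's average, whose expectation is at most $V(\omega',S')$ by induction. ∎

**Corollary 7.** $\mathbb E\,\Gamma\le(1+3C/L)\,c$.

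*Proof.* Consider a block starting with epoch $i$ in state $\omega$. Apply both parts of Lemma 6 with $y=\mathbf 1_{R_i}$ and $d=L^4$. The planner's expected payment in the block is at most $V(\omega,R_i)+1/L$.

To bound $V$, start from $R_i$ and apply Lemma 4 with $Y_t=S^\pi_t$. If the block ends at $t_j$, then
$$|R_j\setminus S_{\rm end}|\le D_j+|S^\pi_{t_j}\setminus S_{\rm end}|.$$
So the block cost of this policy is at most $D_i+D_j$ plus the number of faults of $\pi$ in the block. The term $D_j$ is absent if the block never ends.

Each index $i\ge1$ is a block boundary with probability $1/L$, independently of the guide. Also $D_0=0$, and there are at most $\sum_i m_i$ blocks. Hence
$$\mathbb E\,\Gamma\le c+\frac2L\,\mathbb E\sum_iD_i+\frac1L\,\mathbb E\sum_i m_i,$$
and Lemma 5 applies. ∎

## 5. Rounding and repair

Draw independent uniform thresholds $u_p\in[0,1)$ once, and put
$$X_t=\{p:u_p<x_t(p)\}.$$
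Then $X_0=S_0$ and $r_t\in X_t$. Since the planner pays for every increase of a coordinate,
$$\mathbb E\sum_t|X_t\setminus X_{t-1}|\le\mathbb E\,\Gamma. \tag{10}$$
The sets $X_t$ may have the wrong size. Define
$$v_i=\max_{t_i\le t<t_{i+1}}\bigl||X_t|-k\bigr|.$$

**Lemma 8.** Conditional on the entire run of the source, guide and planner, $\mathbb E\,v_i\le4\mu_i/L^2+w_i/L$.

*Proof.* By (5), it suffices to bound the expected maximum of $\bigl||X_t|-|x_t|\bigr|$ over the epoch by $3\mu_i/L^2$. If $\mu_i\le L^7$, then $x_t$ is integral and this maximum is zero.

Otherwise, split $[t_i,t_{i+1})$ at the decisions into at most $L^3+1$ intervals. In an interval starting at $s$,
$$|X_t|-|x_t|=\sum_{p\text{ not requested in }(s,t]}\bigl(\mathbf 1[u_p<x_s(p)]-x_s(p)\bigr).$$
The summands are independent and centered. By (3), their total variance is at most $\sum_{p\in\operatorname{supp}x_s}(1-x_s(p))\le\mu_i$.

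List the pages in reverse order of their next request. The displayed quantities are then partial sums, so Doob's $L^2$ inequality bounds the expectation of their maximum square by $4\mu_i$. Over the whole epoch, the expected maximum is thus at most
$$\sqrt{4\mu_i(L^3+1)}\le3\mu_i/L^2,$$
where we used $\mu_i>L^7$. ∎

**Lemma 9.** One can compute online, in polynomial time per request, sets $Y_t\subseteq X_t$ with $Y_0=S_0$, $r_t\in Y_t$ and $|Y_t|\le k$, such that
$$\mathbb E\sum_t|Y_t\setminus Y_{t-1}|\le\mathbb E\sum_t|X_t\setminus X_{t-1}|+36\,\mathbb E\sum_iv_i.$$

*Proof.* Draw an independent uniformly random order of the pages, and condition on everything else.

Split $[t_i,t_{i+1})$ into an *early part*, before the epoch's first new page is requested, and a *late part*, from that request on. Let $U_t$ be the set of pages that lie in $A_i$ or outside $R_i$ and have not been requested in $(t_i,t]$. In the late part the epoch has not yet ended, so fewer than $m_i$ new pages have been requested and more than $2m_i$ pages of $A_i$ remain unrequested. Hence
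$$n-|U_t|\le k-m_i\qquad\text{in the late part}. \tag{11}$$

Define a set of candidates by $B_t=X_t\setminus R_i$ in the early part and $B_t=X_t\cap U_t$ in the late part. Let $Z_t$ consist of the first
$$\min\Bigl(|B_t|,\ \max_{t_i\le s\le t}(|X_s|-k)_+\Bigr)$$
candidates in the random order. Put $Y_t=X_t\setminus Z_t$.

The current request is never a candidate, so $r_t\in Y_t$. If $Z_t\ne B_t$, then $|Y_t|\le k$ by the size of $Z_t$. If $Z_t=B_t$, then $Y_t\subseteq R_i$ in the early part, and (11) applies in the late part. So $|Y_t|\le k$ always.

A page of $Y_t\setminus Y_{t-1}$ lies either in $X_t\setminus X_{t-1}$ or in $Z_{t-1}$. Call the second event a *return*. Since $|Z_t|\le v_i$, leaving the two parts of epoch $i$ causes at most $2v_i$ returns.

Within a part, pages enter $X_t$ only when requested, so $B_t$ only shrinks. The running maximum only grows. Thus a page of $Z_{t-1}$ that remains a candidate stays in $Z_t$. A return within a part can therefore occur only in the late part, and only when $r_t\in Z_{t-1}$.

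This requires $r_t\in U_{t-1}$, which happens at most $|A_i|+m_i\le17m_i$ times. If $v_i\ge m_i/2$, this is at most $34v_i$. Otherwise, (11) gives
$$|B_{t-1}|\ge(k-v_i)-(k-m_i)>m_i/2.$$
The set $Z_{t-1}$ is a uniformly random subset of $B_{t-1}$ of fixed size at most $v_i$. Each of these requests therefore causes a return with probability at most $2v_i/m_i$. The expected number is again at most $34v_i$. ∎

**Proof of Theorem 1.** Apply Lemma 4 to the sets $Y_t$. By (10), Lemmas 8 and 9, and inequalities (2) and (4), the expected number of faults is at most
$$\Bigl(1+\frac{36}L\Bigr)\mathbb E\,\Gamma+\frac{144}L\,\mathbb E\sum_i m_i .$$
By Corollary 7 and Lemma 5, this is $(1+O(1/L))\,c$. Take $L$ to be a sufficiently large constant times $1/\varepsilon$, and take the infimum over $\pi$. Each request causes at most one decision, which dominates the running time. ∎

## 6. Long runs and unknown sources

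**Proof of Theorem 2.** We assume $\varepsilon\le1/2$ and prove a factor $1+O(\varepsilon)$. Rescaling $\varepsilon$ gives the theorem.

*Segments.* Put $W=\lceil k/\varepsilon\rceil$ and cut the requests into segments as follows. From a segment's start, greedily form *phases*, which are maximal runs with at most $k$ distinct pages. The segment ends with the first request of phase $W+1$.

Between the second request of a phase and the first request of the next, inclusive, there are $k$ distinct pages other than the phase's first page. So every policy faults at least $W$ times in a completed segment. Conversely, the *marking rule* evicts a page not yet requested in the current phase. From any point, it finishes a segment with at most $B_0=k(W+1)$ faults.

To *cap* a policy, switch to the marking rule once it has made $\lceil B_0/\varepsilon\rceil$ faults in the segment. On every sequence, this multiplies its cost by at most $1+\varepsilon$ and bounds the cost by some $B=O(k^2/\varepsilon^2)$.

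*The policy.* In each segment, run the capped policy of Theorem 1 from the current cache. Its source is $\mathcal M$, conditioned on the history and stopped at the segment's end. This source has $\mathrm{OPT}\le B_0$. One call to its simulator takes $O(B_0)$ calls to the simulator of $\mathcal M$, by also stopping at each page that is new to the current phase.

*Analysis.* Fix $T$ and assume the divergence is finite. Let $\mathcal P'$ follow $\mathcal P$ for $T$ steps and the conditional laws of $\mathcal M$ afterwards. Let $\pi$ be any deterministic policy for the first $T$ requests, continued by the marking rule.

Condition on the past at the start of a segment. Let $f$ be our cost in the segment and $c_\pi$ that of $\pi$. Let $g$ be the cost of the capped policy that starts from our cache and follows $\pi$ by Lemma 4. Then $f,g\in[0,B]$, and
$$g\le(1+\varepsilon)(k+c_\pi),\qquad \mathbb E_{\mathcal M}f\le(1+\varepsilon)^2\,\mathbb E_{\mathcal M}\,g.$$

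Let $\kappa$ be the divergence between the conditional laws of the segment under $\mathcal P'$ and $\mathcal M$. The variational inequality for relative entropy states that $\mathbb E_{\mathcal P'}\psi\le\kappa+\ln\mathbb E_{\mathcal M}e^\psi$ for bounded $\psi$. Apply it to $\psi=\varepsilon f/B$ and to $\psi=-\varepsilon g/B$. Using $e^u\le1+u+\varepsilon|u|$ for $|u|\le\varepsilon$, we get
$$\mathbb E_{\mathcal P'}f\le(1+\varepsilon)\mathbb E_{\mathcal M}f+\frac{B\kappa}\varepsilon,\qquad(1-\varepsilon)\mathbb E_{\mathcal M}\,g\le\mathbb E_{\mathcal P'}g+\frac{B\kappa}\varepsilon.$$
Consequently,
$$\mathbb E_{\mathcal P'}f\le(1+O(\varepsilon))\,\mathbb E_{\mathcal P'}(k+c_\pi)+O(B\kappa/\varepsilon).$$

Sum over the segments that meet the first $T$ requests. In all but the last, $k\le\varepsilon c_\pi$. In the last, $\pi$ has at most $B_0$ faults after time $T$. By the chain rule, the expected sum of the terms $\kappa$ is $\mathrm{KL}(\mathcal P_T\|\mathcal M_T)$. Taking the infimum over $\pi$ proves the theorem. ∎

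**Unknown parameters.** Laplace's add-one rule on $n$ symbols gives a string of length $t$ with symbol counts $t_1,\dots,t_n$ the probability
$$\binom{t+n-1}{n-1}^{-1}\binom{t}{t_1,\dots,t_n}^{-1}.$$
This is at least $(t+1)^{-n}$ times its probability under any i.i.d. law.

In the LRU stack model, the initial stack is given and the stack depths of the requests are i.i.d. Let $\mathcal M$ generate the depths by Laplace's rule. The divergence is then at most $n\ln(T+1)$. For an unknown Markov chain, let $\mathcal M$ use a uniform first request and a separate Laplace rule for each row. The divergence is at most $\ln n+n^2\ln(T+1)$.

Given $T$, both models can be simulated in time $\mathrm{poly}(n,T)$ per call. In both cases the additive term of Theorem 2 is $\mathrm{poly}(n,1/\varepsilon)\log(T+1)$, without training data.

## 7. Lower bounds

### Proof of Theorem 3(a)

Independent Set is NP-complete on cubic graphs [GJ]. Given an instance with target size $s$, take two disjoint copies of the graph and put $h=2s-1$. The result is a cubic graph on $b$ vertices whose independence number is either at least $h+1$ (*yes*) or at most $h-1$ (*no*). We may assume $b\ge10$ and $1\le h\le b/2$.

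There is a page for each vertex and each edge, so $n=5b/2$. Let $k=b-h$, and start with only vertices cached. Put $\gamma=b^{-10}$. The chain moves as follows.

- From a vertex, it moves to a uniform vertex with probability $1-\gamma$ and to a uniform edge with probability $\gamma$.
- From an edge $e$, it moves to a uniform vertex outside $e$.

The requests split into independent *rounds*. A round is either *ordinary* (one uniform vertex) or an *excursion* (an edge and then a vertex). Put $a=h/b$.

For a parameter $0\le\varphi\le1/2$, let the potential be $\varphi$ if some edge page is cached and 0 otherwise. Amortized cost is the number of faults plus the change in potential. It is never negative.

Suppose a round starts with no edge page cached. Let $H$ be the set of $h$ missing vertices. An ordinary round has expected amortized cost $a$.

In an excursion through $e$, one more vertex is evicted, giving a missing set $H'$. The second request faults with probability $f=|H'\setminus e|/(b-2)$. The expected amortized cost is therefore at least $1+\varphi+(1-\varphi)f$, with equality if $e$ is evicted at that fault. Moreover,
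$$|H'\setminus e|\ge|H\setminus e|+\mathbf 1[e\subseteq H],$$
with equality if a cached endpoint of $e$ is evicted whenever there is one. By regularity, $\mathbb E_e|H\setminus e|=h(b-2)/b$. So the excursion has expected amortized cost at least
$$\theta(\varphi)+(1-\varphi)\frac{\Pr_e[e\subseteq H]}{b-2},\qquad\text{where }\theta(\varphi)=1+a+\varphi(1-a). \tag{12}$$
The two eviction rules just described attain equality. Define
$$\varphi_0=\frac1{h+1},\qquad\rho=(1-\gamma)a+\gamma\,\theta(\varphi_0).$$

*No instances.* Use $\varphi=(1-\eta)\varphi_0$ with $\eta=1/(3b^2)$. Every $h$-set contains an edge, so $\Pr_e[e\subseteq H]\ge2/(3b)$. Thus (12) is at least
$$\theta(\varphi_0)-\frac\eta2+\frac1{3b^2}=\theta(\varphi_0)+\frac1{6b^2}.$$
A round starting with no edge page cached therefore costs at least $\rho+\gamma/(6b^2)$.

If an edge page is cached, at least $h+1$ vertices are missing. An ordinary round then costs at least $(h+1)(1-\varphi)/b=a+\eta/b$. So a round from this state costs at least $(1-\gamma)(a+\eta/b)\ge\rho+\gamma$.

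Hence every policy has at least $t\bigl(\rho+\gamma/(6b^2)\bigr)-1$ expected faults in $t$ rounds.

*Yes instances.* Use $\varphi=\varphi_0$, and let $I$ be an independent set of size $h+1$. Consider the policy that acts as follows at a fault.

- If an edge page is cached, evict it.
- Otherwise, on an edge request, evict a cached endpoint if there is one, and any vertex if not.
- Otherwise, on a vertex request, evict a cached vertex of $I$. One exists because only $h$ vertices are missing.

At most one edge page is ever cached. Every ordinary round has expected amortized cost exactly $a$, since $(h+1)(1-\varphi_0)/b=a$.

Call the cache *good* if it has no edge page and $H\subseteq I$. By (12), an excursion from a good cache costs $\theta(\varphi_0)$. Any excursion costs at most $\theta(\varphi_0)+2$.

The cache is good after a run of ordinary rounds that requests every vertex and then every vertex again. Indeed, the first sweep removes any edge page, and afterwards only vertices of $I$ are evicted. Two sweeps take at most $2b^2$ ordinary rounds in expectation. Looking back $b^6$ rounds, we see that after the first $b^6$ rounds the cache fails to be good with probability at most
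$$b^6\gamma+2b^2/b^6=3b^{-4}.$$
So this policy has at most $t(\rho+6\gamma b^{-4})+O(b^6)$ expected faults in $t$ rounds.

*Conclusion.* The two rates per round differ by at least $\gamma/(12b^2)$, and the smaller is below 2. Their ratio therefore exceeds $(1+n^{-13})^2$. The number of requests in $t$ rounds differs from $(1+\gamma)t$ by at most $\sqrt t$ in expectation. So the same gap holds for fault rates per request, which proves NP-hardness.

All the error terms are negligible at some horizon $T=\mathrm{poly}(b)$, as is the additive term of Theorem 2 for a suitable $\varepsilon=1/\mathrm{poly}(b)$. If that theorem's guarantee could be met in time polynomial in $1/\varepsilon$ and the input size, polynomially many simulations of the policy would distinguish the two cases. ∎

### Proof of Theorem 3(b)

We use the following theorem of Manurangsi [M]. Given a set system of size $s$ in which some $h$ sets cover the universe, consider the task of finding $h$ sets that cover a fraction $1-1/e+\delta$. Under randomized Gap-ETH, for every constant $\delta>0$ and every function $f$, this cannot be done in time $f(h)\,s^{o(h)}$.

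Let $\mathcal F$ be such a family, and let $\mathcal F_u$ consist of its sets containing the element $u$. The pages are the members of $\mathcal F$ together with $z_0,\dots,z_h$. The initial cache is $\mathcal F$, so $k=|\mathcal F|$. The source has three stages.

1. Make $2h+2$ passes over $z_1,\dots,z_h$.
2. Draw a uniform element $u$, and make $2h+2$ passes over $(\mathcal F\setminus\mathcal F_u)\cup\{z_0\}$.
3. Make one pass over $\mathcal F_u$.

This is a hidden Markov source of polynomial size and horizon. The argument applies even if its state is revealed.

First, $\mathrm{OPT}\le2h+1$. In stage 1, evict a cover $H$ of size $h$. Stage 2 needs $|H\setminus\mathcal F_u|+1\le h$ loads, for which we evict pages among $z_1,\dots,z_h$. Stage 3 needs $|H\cap\mathcal F_u|$ loads, for which we evict the remaining pages $z_j$.

Now take any policy and condition on its behavior in stage 1. If it faults in every pass, put $\Delta=1$. Otherwise, during its first fault-free pass, a set $H$ of exactly $h$ members of $\mathcal F$ is missing. Let $\Delta$ be the fraction of elements that $H$ leaves uncovered.

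We claim that the conditional expected cost is at least $2h+1+\Delta$. This is clear in the first case. In the second, the policy faults on each $z_j$ and on each page of $H$. Suppose $u$ is uncovered. Then either the policy faults in all $2h+2$ passes of stage 2, or at some time it holds all of $(\mathcal F\setminus\mathcal F_u)\cup\{z_0\}$. At that time it lacks a page of $\mathcal F_u$. This page is not in $H$ and causes an additional fault in stage 3. The claim follows.

For $\varepsilon=1/(30h)$, a $(1+\varepsilon)$-approximate policy thus has $\mathbb E\Delta\le1/10$. Running it through stage 1 yields, with probability at least $7/10$, a family of $h$ sets covering more than $2/3$ of the universe. Since $2/3>1-1/e$, a running time of $f(1/\varepsilon)s^{o(1/\varepsilon)}$ would contradict Manurangsi's theorem. ∎

## 8. Remaining questions

The constants in the scheme are large, so it determines what is possible in polynomial time without giving a practical eviction rule. For hidden Markov sources, the best exponent lies between order $1/\varepsilon$ (under Gap-ETH) and order $\varepsilon^{-11}$. For chains whose states are the pages themselves, Theorem 3 leaves open a running time of $f(\varepsilon)\,\mathrm{poly}(n)$. We also leave open the case of arbitrary page weights.
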